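\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fct}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{qst}[thm]{Question}

\renewcommand{\theenumi}{\roman{enumi}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\rH}{\overline{H}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\ad}{ad}

\begin{document}

\title{Higher property (T) for locally compact groups without lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  For a second countable locally compact group $G$ of type $CP_n$, we show that $H^n(G,V)$ vanishes for every unitary representation $V$ as soon as the reduced cohomology in degree $n$ vanishes for every irreducible one.
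  In this case $H^{n+1}(G,V)$ is always Hausdorff, and both conclusions persist for Banach representations that are close to being unitary.
  This extends Shalom's theorem to all degrees, and removes the hypothesis of a cocompact lattice from a theorem of Bader and Sauer.

  For a connected Lie group, we show that the vanishing is equivalent to a sum of squares identity over the enveloping algebra.
  In particular, a simply connected Lie group with Laplacian $\Delta$ has property (T) if and only if $\Delta^2 + \Delta^N - \varepsilon \Delta$ is a sum of hermitian squares for some $N \geq 2$ and $\varepsilon > 0$, and identities of this kind determine the exact spectral gap.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

A second countable locally compact group has Kazhdan's property (T) when its first cohomology vanishes in every unitary representation.
The higher analogues of property (T) ask for the same in higher degrees (see Bader and Sauer \cite{BS2} for a survey).
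A condition of this form quantifies over a class of representations that is seldom understood in full, and one would like to trade it for something that can be checked.
Two such trades are known.
\begin{enumerate}
\item One may restrict attention to reduced cohomology and to irreducible representations.
  In degree one, and for every compactly generated group, this is a theorem of Shalom \cite{Sha}.
  In higher degrees it was proved by Bader and Sauer \cite{BS1}, for discrete groups with suitable finiteness properties and for locally compact groups that contain such a group as a cocompact lattice.
\item One may exhibit a single algebraic identity.
  Ozawa \cite{Oza} showed that a finitely generated group with Laplacian $\Delta$ has property (T) if and only if $\Delta^2 - \varepsilon \Delta$ is a sum of hermitian squares in the group ring, for some $\varepsilon > 0$.
  Bader and Nowak \cite{BN2} gave a criterion in higher degrees, using matrices over the group ring.
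\end{enumerate}

Apart from Shalom's theorem, all these results go through a discrete group.
For semisimple groups much more is known (see Bader, Glasner, Gorfine and Sauer \cite{BGGS}), but this leaves the first question open for groups without a cocompact lattice, such as $\mathrm{SL}_3(\bR) \ltimes \bR^3$ or any non-unimodular group.
As far as we know, the second has remained open for Lie groups, where the natural substitute for the group ring is the enveloping algebra.
In each case the discrete argument meets a definite obstacle.
\begin{itemize}
\item The proof of Bader and Sauer takes the ultrapower of a complex of Banach spaces.
  The continuous cochains on a locally compact group only form a Fr\'echet space, and an ultralimit of continuous cochains need not be continuous, or even measurable.
\item The proof of Ozawa produces a positive functional, and then a representation of the group.
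  An enveloping algebra has $*$-representations that come from no representation of the group (Nelson \cite{Nel}).
  Moreover, an element that is positive in all unitary representations need not be a sum of squares, as is already the case for polynomials on $\bR^2$.
\end{itemize}

We show that both trades can be made nonetheless.
In Section~\ref{sec:Cochains} we use the finiteness property $CP_n$, which for $n = 1$ is compact generation, to construct an operator on cochains that is homotopic to the identity and turns a bound on one fixed compact set into equicontinuity everywhere.
In Section~\ref{sec:Ultraproducts} we combine it with the non-degenerate ultraproduct of \cite{CCS,BYG}, and obtain Shalom's theorem in degree $n$ for every group of type $CP_n$ (Theorem~\ref{thm:Shalom}).
In Section~\ref{sec:Squares} we prove a Positivstellensatz without denominators for matrices over an enveloping algebra, in which one term of high degree serves to exclude the non-integrable representations.
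The counterparts of the theorems of Ozawa and of Bader and Nowak are deduced in Section~\ref{sec:Lie} (Theorems~\ref{thm:Ozawa} and~\ref{thm:BaderNowak}).
We obtain no bound on the degree of the additional term, and we do not decide whether it can be omitted.

\section{Continuous cochains and finiteness}
\label{sec:Cochains}

Throughout, $G$ is a second countable locally compact group with a left Haar measure, and the letter $Q$, with or without decorations, denotes a compact subset of $G$.
A \emph{representation} of $G$ is a complex Banach space $E$ with a strongly continuous action $\pi$ by bounded operators.
The norms $\|\pi(g)\|$ are then bounded on compact sets.

We let $C^k(E)$ denote the space of continuous maps $c\colon G^{k+1} \rightarrow E$ such that $c(gx) = \pi(g) c(x)$, where $G$ acts diagonally on $G^{k+1}$.
It is a Fr\'echet space for the semi-norms
\begin{gather*}
  \|c\|_Q = \sup \, \bigl\{ \|c(x)\| : x \in Q^{k+1} \bigr\}.
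\end{gather*}
With the usual differential $d$, these spaces compute the \emph{continuous cohomology} $H^k(G,E)$.
The \emph{reduced cohomology} $\rH^k(G,E)$ is the quotient of the cocycles by the closure of the coboundaries.
Thus $H^k(G,E)$ is Hausdorff if and only if $d C^{k-1}(E)$ is closed.

\begin{dfn}
  A sequence of representations $(E_i,\pi_i)$ is \emph{locally bounded} if $\sup_i \sup_{g \in Q} \|\pi_i(g)\| < \infty$ for every $Q$.
  A sequence of cochains $c_i \in C^k(E_i)$ is \emph{regular} if it is uniformly bounded and equicontinuous on every compact subset of $G^{k+1}$.
\end{dfn}

Our operators on cochains will be obtained by duality.
Let $M_k$ be the space of compactly supported real measures on $G^{k+1}$, and let $M_{-1} = \bR$.
The boundary map $\partial\colon M_k \rightarrow M_{k-1}$ is the alternating sum of the marginals, and on $M_0$ it is the total mass.
We identify $x \in G^{k+1}$ with the Dirac measure $\delta_x$.

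By a \emph{kernel} we mean a map $\Phi\colon G^{k+1} \rightarrow M_l$ such that $x \mapsto \int f \, d\Phi(x)$ is continuous for every continuous $f$, and such that the support of $\Phi(x)$ stays in a compact set when $x$ does.
By the uniform boundedness principle, the total variation of $\Phi(x)$ is bounded on compact sets.
A kernel extends by integration to a linear map $M_k \rightarrow M_l$, and a composition of kernels is a kernel.
An equivariant kernel defines a map
\begin{gather*}
  \Phi^*\colon C^l(E) \rightarrow C^k(E), \qquad \Phi^* c(x) = \int c \, d\Phi(x).
\end{gather*}
Indeed, $\Phi^* c$ is continuous, since on a compact set $c$ is a uniform limit of continuous maps with finite-dimensional range.
For every $Q$ there exist $Q'$ and $C$, which do not depend on $E$, such that
\begin{gather}
  \label{eq:Kernel}
  \|\Phi^* c\|_Q \leq C \|c\|_{Q'}.
\end{gather}

\begin{dfn}
  \label{dfn:CP}
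  A measure in $M_k$ is \emph{$Q$-small} if $y_i^{-1} y_j \in Q$ for every $y$ in its support and all $i,j$.
  The group $G$ is \emph{of type $CP_n$} if for every $Q$ there exists $Q'$ with the following property: for $0 \leq k < n$, every finitely supported $Q$-small cycle in $M_k$ is the boundary of a finitely supported $Q'$-small member of $M_{k+1}$.
\end{dfn}

This is the condition of Abels and Tiemeyer \cite{AT}, taken with real coefficients, which only makes it weaker.
For $n = 1$ it says that $G$ is compactly generated, and for a discrete group it is the property $FP_n(\bR)$.
It holds for every group with a cocompact lattice of type $FP_n(\bR)$.
It holds for all $n$ when $G$ is a connected Lie group, or when $G$ acts properly and cocompactly on a contractible locally finite simplicial complex.

\begin{lem}
  \label{lem:Small}
  Assume that $G$ is of type $CP_n$.
  Then there exist $Q_0$ and equivariant kernels $\Phi_k\colon G^{k+1} \rightarrow M_k$, for $0 \leq k \leq n$, such that every $\Phi_k(x)$ is $Q_0$-small and $\partial \Phi_k = \Phi_{k-1} \partial$, where $\Phi_{-1} = \id$.
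\end{lem}
\begin{proof}
  Let $U$ be a compact symmetric neighbourhood of $1$.
  Choose a set $Y \subseteq G$ that meets every compact set in a finite set, and a continuous partition of unity $(\psi_y : y \in Y)$, with $\psi_y$ supported in $yU$.
  For $g \in G$ let $\nu_g = \sum_y \psi_y(g) \delta_y$, and for $x \in G^{k+1}$ let
  \begin{gather*}
    p(x) = \nu_{x_0} \otimes \cdots \otimes \nu_{x_k},
    \\
    q(x) = \sum_{i=0}^k (-1)^i \, \delta_{x_0} \otimes \cdots \otimes \delta_{x_i} \otimes \nu_{x_i} \otimes \cdots \otimes \nu_{x_k}.
  \end{gather*}
  On $M_{-1}$ let $p = \id$ and $q = 0$.
  These are kernels (not equivariant ones), and they send $Q$-small measures to $UQU$-small ones.
  We have $\partial p = p \partial$, and the prism formula gives $\partial q + q \partial = p - \id$.

  Let $\Phi_0 = \id$.
  Assume that $1 \leq k \leq n$ and that $\Phi_{k-1}$ has been constructed, with $Q$-small values.
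  Let $Z \subseteq M_{k-1}$ be the space of $UQU$-small cycles supported on finite subsets of $Y^k$.
  Applying Definition~\ref{dfn:CP} to a basis of $Z$, we obtain $Q'$ and a linear map $F\colon Z \rightarrow M_k$, with $Q'$-small values, such that $\partial F = \id$.
  For $x \in G^{k+1}$ with $x_0 = 1$, the measure $z(x) = \Phi_{k-1}(\partial x)$ is a $Q$-small cycle, so $p z(x) \in Z$.
  Define
  \begin{gather*}
    \Phi_k(x) = F p z(x) - q z(x).
  \end{gather*}
  This measure is $(Q' \cup UQU)$-small, and its boundary is $z(x)$.
  When $x$ ranges over a compact set, $p z(x)$ varies continuously in a finite-dimensional subspace of $Z$, on which $F$ is automatically continuous.
  Therefore the formula $\Phi_k(x) = x_0 \Phi_k(x_0^{-1} x)$ extends $\Phi_k$ to an equivariant kernel, which is as required.
\end{proof}

\begin{prp}
  \label{prp:T}
  Assume that $G$ is of type $CP_n$, where $n \geq 1$.
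  Then there exist $Q_0$ and operators $T\colon C^k(E) \rightarrow C^k(E)$ and $h\colon C^{k+1}(E) \rightarrow C^k(E)$, for $0 \leq k \leq n$, given by equivariant kernels that do not depend on $E$, with the following properties.
  \begin{enumerate}
  \item We have $dT = Td$ on $C^{n-1}(E)$, and $\id = T + dh + hd$ on $C^n(E)$.
  \item For every $E$ and $Q$ there exists $C$ such that $\|Tc\|_Q \leq C \|c\|_{Q_0}$ for all $c$.
  \item If $(E_i)$ is locally bounded, $c_i \in C^k(E_i)$ and $\sup_i \|c_i\|_{Q_0} < \infty$, then $(T c_i)$ is regular.
  \end{enumerate}
\end{prp}
\begin{proof}
  Let $\Phi_k$ and $Q_0$ be as in Lemma~\ref{lem:Small}.
  Let $\mu$ be a probability measure with a density in $C_c(G)$, and let $S_k(x) = x_0 \mu \otimes \cdots \otimes x_k \mu$.
  These are equivariant kernels that commute with $\partial$, and $S_k$ is continuous in total variation.
  Let $H_{-1} = 0$, and define inductively
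  \begin{gather*}
    H_k(x) = \delta_{x_0} \otimes \bigl( x - \Phi_k S_k(x) - H_{k-1}(\partial x) \bigr).
  \end{gather*}
  By induction, the expression in parentheses is a cycle, so it is the boundary of $H_k(x)$.
  In other words, $\id = \Phi_k S_k + \partial H_k + H_{k-1} \partial$.
  The operators $T = S_k^* \Phi_k^*$ and $h = H_k^*$ therefore satisfy the first item.

  If $y$ is in the support of $\Phi_k(x)$, then $y_0^{-1} y \in Q_0^{k+1}$, so $\|c(y)\| \leq \|\pi(y_0)\| \|c\|_{Q_0}$.
  Therefore $\|\Phi_k^* c\|_Q \leq C \|c\|_{Q_0}$, where $C$ only depends on $Q$ and on a bound for $\pi$ on some compact set.
  Together with \eqref{eq:Kernel}, this gives the second item.
  In the situation of the third, the sequence $(\Phi_k^* c_i)$ is uniformly bounded on compact sets, and we conclude by the continuity of $S_k$ in total variation.
\end{proof}

\section{Ultraproducts and vanishing of cohomology}
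\label{sec:Ultraproducts}

Fix a non-principal ultrafilter $\cU$ on $\bN$ and a locally bounded sequence of representations $(E_i,\pi_i)$.
The group acts on the Banach space ultraproduct of the $E_i$, though usually not continuously.
For $\psi \in C_c(G)$, let $\pi_i(\psi) = \int \psi(g) \pi_i(g) \, dg$.

\begin{dfn}
  \label{dfn:Ultraproduct}
  The \emph{non-degenerate ultraproduct} $E_\cU$ is the closed linear span, in the Banach space ultraproduct, of the vectors $[\pi_i(\psi) \zeta_i]$, where $\psi \in C_c(G)$ and $(\zeta_i)$ is bounded.
\end{dfn}

This construction is due to Cherix, Cowling and Straub \cite{CCS}.
The maps $g \mapsto \pi_i(g) \pi_i(\psi) \zeta_i = \pi_i(g\psi) \zeta_i$ are equicontinuous, so $E_\cU$ is a (strongly continuous) representation.
For unitary representations, Ben Yaacov and Goldbring \cite[Section~3]{BYG} identified $E_\cU$ with the closure of the set of vectors that admit equicontinuous representatives.
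We need the corresponding statement for cochains.

\begin{lem}
  \label{lem:Limit}
  If $c_i \in C^k(E_i)$ form a regular sequence, then $c(x) = [c_i(x)]$ defines a cochain $c = [c_i] \in C^k(E_\cU)$.
  It satisfies $dc = [dc_i]$, and $\|c\|_Q = \lim_\cU \|c_i\|_Q$ for every $Q$.
  The cochains of this form are dense in $C^k(E_\cU)$.
\end{lem}
\begin{proof}
  The maps $g \mapsto \pi_i(g) c_i(x) = c_i(gx)$ are equicontinuous.
  Therefore, if $\psi$ is a probability density supported near $1$, then $\pi_i(\psi) c_i(x)$ is close to $c_i(x)$, uniformly in $i$.
  It follows that $c(x) \in E_\cU$.
  Equicontinuity also implies that $c$ is continuous, and that the supremum over a compact set commutes with $\lim_\cU$.
  The identity for $dc$ is clear.

  Now let $b \in C^k(E_\cU)$.
  On any compact subset of $G^k$, the map $y \mapsto b(1,y)$ can be uniformly approximated by a finite sum $\sum_j f_j(y) \xi_j$, where the $f_j$ are continuous scalar functions and the $\xi_j = [\xi_{j,i}]$ are generators as in Definition~\ref{dfn:Ultraproduct}.
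  The cochains
  \begin{gather*}
    b_i(x) = \sum_j f_j(x_0^{-1} x_1, \ldots, x_0^{-1} x_k) \, \pi_i(x_0) \xi_{j,i}
  \end{gather*}
  form a regular sequence, and $[b_i]$ can be made arbitrarily close to $b$ in this manner.
\end{proof}

For a discrete group with suitable finiteness properties, the following is the ultrapower technique of \cite[Section~3]{BS1}.

\begin{thm}
  \label{thm:Transfer}
  Assume that $G$ is of type $CP_n$, where $n \geq 1$, and that $\rH^n(G,E_\cU) = 0$.
  Then for $\cU$-almost every $i$, the space $H^n(G,E_i)$ vanishes and $H^{n+1}(G,E_i)$ is Hausdorff.
\end{thm}
\begin{proof}
  Let $Q_0$, $T$ and $h$ be as in Proposition~\ref{prp:T}.
  Choose $Q_0 \subseteq Q_1 \subseteq Q_2 \subseteq \cdots$ such that every compact set is contained in some $Q_j$.
  By \eqref{eq:Kernel} we may assume that $\|hc\|_{Q_0} \leq C \|c\|_{Q_1}$ for all cochains of degree $n$, with one constant $C$ for all representations.
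  For $j \geq 1$, say that $E$ is \emph{$j$-good} if for every $c \in C^n(E)$ and $r > 0$ such that
  \begin{gather}
    \label{eq:GoodHypothesis}
    \|c\|_{Q_1} \leq r, \qquad \|dc\|_{Q_j} \leq r/j,
  \end{gather}
  there exists $b \in C^{n-1}(E)$ such that
  \begin{gather}
    \label{eq:GoodConclusion}
    \|b\|_{Q_0} \leq jr, \qquad \|c - db\|_{Q_1} \leq r/2.
  \end{gather}

  We claim that for some $j$, $\cU$-almost every $E_i$ is $j$-good.
  Assume not, and let $j(i)$ be the greatest $j \leq i$ such that $E_i$ is not $j$-good.
  This is defined for $\cU$-almost every $i$, and $\lim_\cU j(i) = \infty$.
  Let $c_i$ witness that $E_i$ is not $j(i)$-good, with $r = 1$, and let $c_i = 0$ when $j(i)$ is undefined.
  Then every semi-norm of $dc_i$ tends to zero along $\cU$.
  By \eqref{eq:Kernel}, the same holds for $h d c_i$, and hence for $d T c_i = d c_i - d h d c_i$.
  The sequence $(T c_i)$ is regular, so $[T c_i]$ is a cocycle with values in $E_\cU$.
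  By hypothesis and by Lemma~\ref{lem:Limit}, there exists a regular sequence $(b_i)$ such that $\lim_\cU \|T c_i - d b_i\|_{Q_1} < 1/2$.
  The cochains $b_i' = b_i + h c_i$ are bounded in $\|\cdot\|_{Q_0}$, and
  \begin{gather*}
    c_i - d b_i' = T c_i - d b_i + h d c_i.
  \end{gather*}
  Therefore, for $\cU$-almost every $i$, the cochain $b_i'$ satisfies \eqref{eq:GoodConclusion} with $j = j(i)$ and $r = 1$.
  This contradicts the choice of $c_i$, and proves the claim.

  Let now $E$ be $j$-good, and let $c = c_0 \in C^n(E)$ be a cocycle, with $\|c\|_{Q_1} \leq r$.
  By induction we obtain $b_m$ and cocycles $c_{m+1} = c_m - d b_m$ such that $\|c_m\|_{Q_1} \leq 2^{-m} r$ and $\|b_m\|_{Q_0} \leq 2^{-m} j r$.
  By Proposition~\ref{prp:T}(ii), we have $T c_m \rightarrow 0$, and the series $b = \sum_m T b_m$ converges in $C^{n-1}(E)$.
  Therefore $Tc = db$ and $c = d(b + hc)$, so $H^n(G,E) = 0$.

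  Finally, let $(c_m)$ be any sequence in $C^n(E)$ such that $d c_m \rightarrow 0$.
  Choose $r_m > j \|d c_m\|_{Q_j}$ tending to zero.
  As long as $\|c_m\|_{Q_1} > r_m$, condition \eqref{eq:GoodHypothesis} holds with $r = \|c_m\|_{Q_1}$, so we may halve this semi-norm by subtracting a coboundary.
  Thus, without changing $d c_m$, we may assume that $\|c_m\|_{Q_1} \leq r_m$.
  Then $c_m' = T c_m + h d c_m$ tends to zero, and $d c_m' = d c_m$.
  This shows that the continuous bijection $C^n(E) / \ker d \rightarrow d C^n(E)$ has a continuous inverse.
  Therefore $d C^n(E)$ is complete, and so closed.
\end{proof}

Consider a class of Banach spaces that is stable under ultrapowers and closed subspaces, such as the super-reflexive spaces.
By Theorem~\ref{thm:Transfer}, if $\rH^n(G,E)$ vanishes for all isometric representations on spaces in the class, then so does $H^n(G,E)$.
For Hilbert spaces we may also disintegrate.

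\begin{fct}
  \label{fct:Blanc}
  Let $V = \int^\oplus V_t \, dt$ be a direct integral decomposition of a separable unitary representation of $G$.
  If $\rH^n(G,V_t) = 0$ for almost every $t$, then $\rH^n(G,V) = 0$.
\end{fct}
\begin{proof}
  See Blanc \cite[Th\'eor\`eme~7.2]{Bla}.
\end{proof}

Let us say that a representation $(E,\pi)$ is \emph{$(Q,\varepsilon)$-unitary} if $\|\pi(g)\| \leq 1 + \varepsilon$ for all $g \in Q$, and for all $\xi,\zeta \in E$:
\begin{gather*}
  \|\xi + \zeta\|^2 + \|\xi - \zeta\|^2 \leq (2 + \varepsilon) \bigl( \|\xi\|^2 + \|\zeta\|^2 \bigr).
\end{gather*}
By Clarkson's inequalities, every isometric representation on an $L^p$ space is $(Q,\varepsilon)$-unitary, provided that $p$ is close enough to $2$.

\begin{thm}
  \label{thm:Shalom}
  Let $G$ be a second countable locally compact group of type $CP_n$, where $n \geq 1$.
  Then the following are equivalent:
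  \begin{enumerate}
  \item $\rH^n(G,V) = 0$ for every irreducible unitary representation $V$.
  \item There exist $Q$ and $\varepsilon > 0$ such that $H^n(G,E) = 0$ and $H^{n+1}(G,E)$ is Hausdorff for every $(Q,\varepsilon)$-unitary representation $E$.
  \item $H^n(G,V) = 0$ and $H^{n+1}(G,V)$ is Hausdorff for every unitary representation $V$.
  \item $H^n(G,V) = 0$ for every unitary representation $V$.
  \end{enumerate}
  If $G$ has property (T), then \textup{(i)}, \textup{(iii)} and \textup{(iv)} are also equivalent when restricted to representations without non-zero invariant vectors.
\end{thm}
\begin{proof}
  (i) $\Longrightarrow$ (ii).
  Every cocycle takes its values in a separable subrepresentation.
  Therefore, by Fact~\ref{fct:Blanc}, we have $\rH^n(G,V) = 0$ for every unitary $V$.
  Let $(Q_i)$ be increasing, and such that every compact set is contained in some $Q_i$.
  If (ii) fails, then for each $i$ there is a $(Q_i,2^{-i})$-unitary counterexample $E_i$.
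  This sequence is locally bounded, and $G$ acts on $E_\cU$ by isometries.
  The parallelogram inequality holds in $E_\cU$ with the constant $2$.
  Applied to $\xi + \zeta$ and $\xi - \zeta$ it yields the opposite inequality, so $E_\cU$ is a Hilbert space.
  Thus $\rH^n(G,E_\cU) = 0$, contradicting Theorem~\ref{thm:Transfer}.

  (ii) $\Longrightarrow$ (iii) $\Longrightarrow$ (iv) $\Longrightarrow$ (i).
  Clear.

  For the last assertion we need only prove that (i) implies (iii).
  Assume that $V$ has no non-zero invariant vector, and let $E_i = V$ for all $i$.
  By property (T) there exist $Q$ and $\varepsilon > 0$ such that $\|db\|_Q \geq \varepsilon \|b(1)\|$ for all $b \in C^0(V)$.
  By Lemma~\ref{lem:Limit}, the same holds in $C^0(E_\cU)$, so $E_\cU$ has no non-zero invariant vector.
  Its separable subrepresentations are then direct integrals of non-trivial irreducible ones, and we conclude by Fact~\ref{fct:Blanc} and Theorem~\ref{thm:Transfer}.
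\end{proof}

For $n = 1$, the equivalence of (i) and (iv) is Shalom's theorem \cite{Sha}.
Stability statements such as (ii) go back to Fisher and Margulis \cite{FM} in degree one, and to Bader and Nowak \cite{BN1} for discrete groups.
Since property (T) implies compact generation, we find in particular that if $G$ has property (T), then $H^2(G,V)$ is Hausdorff for every unitary representation $V$, whether or not $G$ is compactly presented.

\section{Sums of squares in enveloping algebras}
\label{sec:Squares}

Let $\fg \neq 0$ be a real Lie algebra with basis $X_1,\ldots,X_r$, and let $\widetilde{G}$ be the corresponding connected and simply connected Lie group.
Let $U(\fg)$ be the complex enveloping algebra, with the involution determined by $X_i^* = -X_i$.
Its \emph{Laplacian} is $\Delta = -\sum X_i^2$.
By a \emph{word} of length $|w| = k$ we mean an expression $w = X_{i_1} \cdots X_{i_k}$.

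Fix $m \geq 1$, and let $A$ be the $*$-algebra of $m \times m$ matrices over $U(\fg)$, in which $U(\fg)$ embeds diagonally.
If $V$ is a unitary representation of $\widetilde{G}$ and $V^\infty$ is its space of smooth vectors, then $A$ acts on $(V^\infty)^m$.
Let $A_k \subseteq A$ be the finite-dimensional subspace of matrices whose entries have degree at most $k$.
A \emph{sum of squares} is a finite sum $\sum a_j^* a_j$.
We write $p \preceq_k q$ if $q - p$ is such a sum with all $a_j \in A_k$.

\begin{dfn}
  An element $L \in A$ is \emph{of Laplace type} if $L = L^*$ and $L - \Delta \in A_1$.
\end{dfn}

For the rest of this section, $L$ is of Laplace type.
A non-negative polynomial $P$ on $\bR$, of degree at most $2k$, is the squared modulus of a polynomial of degree at most $k$, so $0 \preceq_{2k} P(L)$.
We begin with an algebraic form of the elliptic estimates.

\begin{lem}
  \label{lem:Elliptic}
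  For every hermitian $p \in A_{2k}$ there exists a real polynomial $P$ of degree at most $k$ such that $p \preceq_k P(L)$.
  In particular, for every hermitian $p \in A_{4k}$ there exists $C$ such that $\pm p \preceq_{2k} C (1 + L^{2k})$.
\end{lem}
\begin{proof}
  Let $W_k = \sum_{|w| \leq k} w^* w$.
  Any $a \in A_k$ is a sum $a_1 + \cdots + a_s$ of words of length at most $k$ multiplied by constant matrices, and
  \begin{gather*}
    s \sum_i a_i^* a_i - a^* a = \sum_{i<j} (a_i - a_j)^* (a_i - a_j).
  \end{gather*}
  Therefore $a^* a \preceq_k C W_k$ for some $C$.
  For $l \leq k$, a hermitian member of $A_{k+l}$ is a sum of terms $a^* b + b^* a$ with $a \in A_k$ and $b \in A_l$, and $a^* b + b^* a \preceq_k \tau a^* a + \tau^{-1} b^* b$ for every $\tau > 0$.
  It follows that $p \preceq_k C W_k$ for hermitian $p \in A_{2k}$, and that $p \preceq_k \frac{1}{2} W_k + C W_{k-1}$ for hermitian $p \in A_{2k-1}$.

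  The latter applies to $W_k - L^k$, since both terms have the same principal symbol as $\Delta^k$.
  Thus $W_k \preceq_k 2 L^k + 2C W_{k-1}$.
  Since $W_0 = 1$, the first assertion follows by induction, and the second follows from the first.
\end{proof}

\begin{fct}
  \label{fct:Nelson}
  \begin{enumerate}
  \item In a unitary representation $V$ of $\widetilde{G}$, the operator $\Delta$ is essentially self-adjoint on $V^\infty$, and $V^\infty$ is the intersection of the domains of the powers of its closure.
  \item Assume that $\fg$ acts by skew-symmetric operators on a pre-Hilbert space $\mathcal{D}$, and that every vector in $\mathcal{D}$ is analytic for each $X_i$.
    Then the completion $V$ of $\mathcal{D}$ carries a unitary representation of $\widetilde{G}$, such that $\mathcal{D} \subseteq V^\infty$ and the two actions of $\fg$ on $\mathcal{D}$ agree.
  \end{enumerate}
\end{fct}
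\begin{proof}
  See Nelson \cite{Nel} for the first item, and Flato, Simon, Snellman and Sternheimer \cite{FSSS} for the second.
\end{proof}

\begin{lem}
  \label{lem:Regularity}
  In a unitary representation $V$ of $\widetilde{G}$, the operator $L$ is essentially self-adjoint on $(V^\infty)^m$.
  The spectral subspaces of its closure $\overline{L}$ that correspond to bounded sets are contained in $(V^\infty)^m$.
  If $\overline{L}$ is invertible, then $L$ is a bijection of $(V^\infty)^m$.
\end{lem}
\begin{proof}
  Let $a = L^k - \Delta^k \in A_{2k-1}$.
  By Lemma~\ref{lem:Elliptic}, applied to $\Delta$, the element $a^* a$ is dominated by a polynomial in $\Delta$ of degree less than $2k$.
  Therefore $a$ is $\Delta^k$-bounded with relative bound zero.
  By Fact~\ref{fct:Nelson}(i) and the Kato--Rellich theorem, $L^k$ is essentially self-adjoint on $(V^\infty)^m$, and its closure has the same domain as $\overline{\Delta}{}^k$.
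  This closure must agree with the self-adjoint extension $\overline{L}{}^k$.
  Thus $(V^\infty)^m$ is the intersection of the domains of the $\overline{L}{}^k$, and the remaining assertions follow.
\end{proof}

The next result is a variant of Nelson's analytic domination argument \cite{Nel}.

\begin{lem}
  \label{lem:Integrable}
  Let $\varphi$ be a linear functional on $A$ such that $\varphi(a^* a) \geq 0$ for all $a$.
  Assume that for some $B,R > 0$ we have $\varphi(L^{2k}) \leq B R^{2k}$ for all $k$.
  Then there exist a unitary representation $V$ of $\widetilde{G}$ and $v \in (V^\infty)^m$ such that $\varphi(a) = \langle av,v \rangle$ for all $a \in A$.
\end{lem}
\begin{proof}
  The GNS construction gives a $*$-representation of $A$ on a pre-Hilbert space, with a cyclic vector $v$ that represents $\varphi$.
  Using the matrix units, we may write this space as $\mathcal{D}^m$, where $\mathcal{D}$ is a $*$-representation of $U(\fg)$, generated by the coordinates of $v$.
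  By Lemma~\ref{lem:Elliptic} there exists $C_0$ such that
  \begin{gather}
    \label{eq:OrderTwo}
    \|w u\| \leq C_0 \bigl( \|u\| + \|L u\| \bigr) \qquad \text{for all} \ u \in \mathcal{D}^m \ \text{and} \ |w| \leq 2.
  \end{gather}
  Let
  \begin{gather*}
    \beta_k = \sup \, \bigl\{ R^{-j} \|w L^j v\| : |w| \leq k, \ j \geq 0 \bigr\}.
  \end{gather*}
  By hypothesis $\beta_0$ is finite, and by \eqref{eq:OrderTwo}, so is $\beta_2$.

  For a word $w$ of length $k$, the Leibniz rule gives $wL = \sum_I (\ad_I L) w_{I^c}$.
  Here $I$ varies over the subsets of $\{1,\ldots,k\}$, the operator $\ad_I$ is the iterated commutator with the letters of $w$ in the positions $I$, and $w_{I^c}$ consists of the remaining letters.
  Each $\ad X_i$ preserves the finite-dimensional space $A_2$.
  Therefore, for some $C_1$ and all $I \neq \emptyset$, the element $\ad_I L$ is a combination of words of length at most two, whose matrix coefficients have total norm at most $C_1^{|I|}$.
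  Isolating the term $Lw$, and applying \eqref{eq:OrderTwo} to $u = R^{-j} w L^j v$ for $|w| \leq k$, we obtain
  \begin{gather*}
    \beta_{k+2} \leq C_0 \left( (1+R) \beta_k + \sum_{l=1}^k \binom{k}{l} C_1^l \beta_{k+2-l} \right).
  \end{gather*}
  Choose $M \geq 1$ such that $C_0 \bigl( (1+R) M^{-2} + e^{C_1/M} - 1 \bigr) \leq 1$.
  Since $\binom{k}{l} (k+2-l)! \leq (k+2)!/l!$, it follows by induction that $\beta_k \leq \beta_2 M^k k!$ for all $k$.
  In particular, $\|X_i^k w v\| \leq \beta_2 M^{k+|w|} (k+|w|)!$ for every word $w$.
  Thus every vector in $\mathcal{D}$ is analytic for each $X_i$, and Fact~\ref{fct:Nelson}(ii) applies.
\end{proof}

\begin{lem}
  \label{lem:Gap}
  Assume that $L$ is a sum of squares, and that $L$ is injective on $(V^\infty)^m$ for every unitary representation $V$ of $\widetilde{G}$.
  Then there exists $\varepsilon > 0$ such that $\overline{L} \geq \varepsilon$ in every such representation.
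\end{lem}
\begin{proof}
  If not, then for each $j \geq 1$ some representation has a unit vector $v_j$ in the spectral subspace of $\overline{L}$ for $[0,1/j]$.
  It is smooth by Lemma~\ref{lem:Regularity}, so we may define $\varphi_j(a) = \langle a v_j,v_j \rangle$.
  Since $\varphi_j(L^{2k}) \leq j^{-2k}$, these functionals are pointwise bounded, by Lemma~\ref{lem:Elliptic}.
  Their limit $\varphi$ along $\cU$ is positive, with $\varphi(1) = 1$ and $\varphi(L^{2k}) = 0$ for $k \geq 1$.
  Lemma~\ref{lem:Integrable} now provides a smooth unit vector $v$ such that $Lv = 0$, a contradiction.
\end{proof}

We can now prove the Positivstellensatz.
The idea of perturbing a non-negative polynomial by a term of high degree comes from Lasserre and Netzer \cite{LN}, and a perturbation of a similar kind was used for the Weyl algebra in \cite{NGAPP}.
For enveloping algebras, Schm\"udgen \cite{Sch} proved a strict Positivstellensatz, which involves denominators and a hypothesis on the principal symbol.

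\begin{thm}
  \label{thm:Positivstellensatz}
  Let $L \in A$ be of Laplace type, and let $p \in A$ be hermitian.
  Assume that $\langle pv,v \rangle \geq 0$ for every unitary representation $V$ of $\widetilde{G}$ and every $v \in (V^\infty)^m$.
  Then for all $\eta,R > 0$, the element
  \begin{gather*}
    p_N = p + \eta + (L/R)^{2N}
  \end{gather*}
  is a sum of squares for all large enough $N$.
\end{thm}
\begin{proof}
  Say that $p \in A_{4l}$, so that $-p \preceq_{2l} C(1 + L^{2l})$ by Lemma~\ref{lem:Elliptic}.
  There exists $B$ such that $C(1 + t^{2l}) \leq B + \frac{1}{2} (t/R)^{2N}$ for all $t \in \bR$ and all $N > l$.
  Therefore
  \begin{gather}
    \label{eq:Absorb}
    -p \preceq_{2N} B + \tfrac{1}{2} (L/R)^{2N}.
  \end{gather}

  Assume that $N > l$ and that $p_N$ is not a sum of squares.
  By separation in the finite-dimensional space of hermitian members of $A_{4N}$, there exists a non-zero hermitian functional $\varphi_N$ on $A_{4N}$ such that $\varphi_N(p_N) \leq 0$ and $\varphi_N(a^* a) \geq 0$ for all $a \in A_{2N}$.
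  Together with \eqref{eq:Absorb}, this gives
  \begin{gather*}
    \varphi_N\bigl( (L/R)^{2N} \bigr) \leq 2B \varphi_N(1).
  \end{gather*}
  If $\varphi_N(1) = 0$, then $\varphi_N = 0$ by Lemma~\ref{lem:Elliptic}, so we may assume that $\varphi_N(1) = 1$.
  Then $\varphi_N(p) \leq -\eta$.
  Since $t^{2k} \leq 1 + t^{2N}$ for $k \leq N$, we also have
  \begin{gather*}
    \varphi_N(L^{2k}) \leq (1 + 2B) R^{2k}, \qquad k \leq N.
  \end{gather*}
  By Lemma~\ref{lem:Elliptic} again, for each fixed $a \in A$ the values $\varphi_N(a)$ are bounded as $N$ grows.

  If there are infinitely many such $N$, then a subsequence of $(\varphi_N)$ converges pointwise to a functional $\varphi$ on $A$.
  It satisfies the hypotheses of Lemma~\ref{lem:Integrable}, so $\varphi(p) \geq 0$.
  On the other hand $\varphi(p) \leq -\eta$, a contradiction.
\end{proof}

\section{Property (T) for Lie groups}
\label{sec:Lie}

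We keep the notation of the previous section, and assume at first that $G = \widetilde{G}$.
The \emph{spectral gap} $\lambda_G$, relative to the chosen basis, is the infimum of the non-zero points of the spectrum of $\overline{\Delta}$, over all unitary representations of $G$.
By Lemma~\ref{lem:Regularity}, if $P$ is a real polynomial and $P(\Delta)$ is a sum of squares, then $P \geq 0$ on each of these spectra.
The same holds for any element of Laplace type.

\begin{fct}
  \label{fct:Delorme}
  A second countable locally compact group has property (T) if and only if $H^1(G,V) = 0$ for every unitary representation $V$.
\end{fct}
\begin{proof}
  This is the Delorme--Guichardet theorem, see \cite[Theorem~2.12.4]{BHV}.
\end{proof}

\begin{thm}
  \label{thm:Ozawa}
  Let $G$ be a connected and simply connected Lie group, and let $\Delta$ be the Laplacian of any basis of $\fg$.
  Then the following are equivalent:
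  \begin{enumerate}
  \item The group $G$ has property (T).
  \item There exist $\varepsilon > 0$ and $N \geq 2$ such that $\Delta^2 + \Delta^N - \varepsilon \Delta$ is a sum of squares in $U(\fg)$.
  \item We have $\lambda_G > 0$.
  \end{enumerate}  Moreover, let $0 < \lambda \leq R$.
  If $\lambda < \lambda_G$, then
  \begin{gather}
    \label{eq:Sharp}
    \Delta^2 - \lambda \Delta + \Delta (\Delta/R)^{2N}
  \end{gather}
  is a sum of squares for all large $N$, and if $\lambda > \lambda_G$, then it is one for at most finitely many $N$.
\end{thm}
\begin{proof}
  (i) $\Longrightarrow$ (ii).
  Let $X$ be the column with entries $X_1,\ldots,X_r$.
  Write $[X_i,X_j] = \sum_k c_{ij}^k X_k$, and let $D$ be the matrix over $U(\fg)$ given by
  \begin{gather*}
    (Dv)_{ij} = X_i v_j - X_j v_i - \sum_k c_{ij}^k v_k, \qquad i < j.
  \end{gather*}
  Let $L = X X^* + D^* D$, which is a sum of squares of $r \times r$ matrices.
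  Up to terms of degree at most one, $(Lv)_j$ is equal to $\Delta v_j + \sum_i [X_i,X_j] v_i$, so $L$ is of Laplace type.
  We also have
  \begin{gather}
    \label{eq:Complex}
    X^* X = \Delta, \qquad DX = 0, \qquad LX = X \Delta.
  \end{gather}

  Let $(V,\pi)$ be a unitary representation, and assume that $v \in (V^\infty)^r$ and $Lv = 0$.
  Then $Dv = 0$ and $X^* v = 0$.
  Consider the $V$-valued one-form on $G$ that takes the value $\pi(g) v_i$ on the left-invariant vector field $X_i$ at $g$.
  Since $Dv = 0$ it is closed, so it has a smooth primitive $b$ with $b(1) = 0$.
  The form is equivariant, so $b(gg') = b(g) + \pi(g) b(g')$.
  By Fact~\ref{fct:Delorme}, there exists $\xi$ such that $b(g) = \pi(g) \xi - \xi$.
  Then $\xi$ is smooth and $v = X \xi$, whence $\|v\|^2 = \langle X^* v,\xi \rangle = 0$.

  By Lemma~\ref{lem:Gap}, there exists $\varepsilon_0 > 0$ such that $\overline{L} \geq \varepsilon_0$ in every unitary representation.
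  Applying this to $X \xi$ we obtain $\|\Delta \xi\|^2 \geq \varepsilon_0 \langle \Delta \xi,\xi \rangle$, so $\lambda_G \geq \varepsilon_0$.
  Let
  \begin{gather*}
    p = X X^* + (\lambda_G / \varepsilon_0) D^* D - \lambda_G.
  \end{gather*}
  By Lemma~\ref{lem:Regularity}, every $v \in (V^\infty)^r$ is of the form $Lu$, with $u$ smooth.
  Thus $v = X \xi + v'$, where $\xi = X^* u$ and $v' = D^* D u$.
  By \eqref{eq:Complex} we have $X^* v' = 0$, so the two summands are orthogonal, and
  \begin{gather*}
    \langle pv,v \rangle
    = \Bigl( \|\Delta \xi\|^2 - \lambda_G \langle \Delta \xi,\xi \rangle \Bigr)
    + \frac{\lambda_G}{\varepsilon_0} \Bigl( \langle L v',v' \rangle - \varepsilon_0 \|v'\|^2 \Bigr)
    \geq 0.
  \end{gather*}
  Let $0 < \lambda < \lambda_G$ and $R > 0$.
  By Theorem~\ref{thm:Positivstellensatz}, for all large $N$ we may write
  \begin{gather*}
    p + (\lambda_G - \lambda) + (L/R)^{2N} = \sum a_j^* a_j.
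  \end{gather*}
  Multiply by $X^*$ on the left and by $X$ on the right.
  By \eqref{eq:Complex}, the left-hand side becomes \eqref{eq:Sharp}, while the right-hand side becomes the sum of the hermitian squares of the entries of the columns $a_j X$.
  Taking $R = 1$ we obtain (ii).

  (ii) $\Longrightarrow$ (iii).
  Every non-zero point $t$ of the spectrum of $\overline{\Delta}$ satisfies $t + t^{N-1} \geq \varepsilon$.

  (iii) $\Longrightarrow$ (i).
  Let $(\xi_j)$ be a sequence of almost invariant unit vectors in a unitary representation, and let $\psi \in C_c^\infty(G)$ be a probability density.
  Then $\zeta_j = \pi(\psi) \xi_j$ is smooth, and $\|\zeta_j\| \rightarrow 1$.
  We have $X_i \zeta_j = \pi(\psi_i) \xi_j$, where $\psi_i \in C_c^\infty(G)$ is a derivative of the left translates of $\psi$, and therefore has integral zero.
  It follows that $\langle \Delta \zeta_j,\zeta_j \rangle \rightarrow 0$, so $0$ belongs to the spectrum of $\overline{\Delta}$.
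  Being isolated, it is an eigenvalue.
  A corresponding eigenvector is smooth and is annihilated by every $X_i$, so it is invariant.

  The first half of the last assertion was proved above.
  For the second, if $\lambda > \lambda_G$, then some $t \in (0,\lambda)$ belongs to the spectrum of $\overline{\Delta}$ in some representation, and $t - \lambda + (t/R)^{2N} < 0$ for large $N$.
\end{proof}

For a given $N$, deciding whether \eqref{eq:Sharp} is a sum of squares is a semi-definite programme of finite size.
Observe also that the identity in (ii) remains true in representations of $\fg$ that do not integrate.
For example, if $\fg$ acts on a manifold by divergence-free vector fields, complete or not, then $\langle (\Delta^2 + \Delta^N) f,f \rangle \geq \varepsilon \langle \Delta f,f \rangle$ for every test function $f$.

Let now $G$ be any connected Lie group, and let $K$ be a maximal compact subgroup, with Lie algebra $\fk$.
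Recall that $G/K$ is diffeomorphic to a Euclidean space.
Choose the basis of $\fg$ to be orthonormal for a $K$-invariant inner product.
The Chevalley--Eilenberg differential $d$ on $\Lambda^\bullet \fg^* \otimes V^\infty$ is given by a matrix over $U(\fg)$, of degree one, that does not depend on $V$.
Let $P$ be the orthogonal projection of $\Lambda^\bullet \fg^*$ onto $\Lambda^\bullet (\fg/\fk)^*$.
For $1 \leq n \leq \dim G/K$, we let $L_n$ be the square matrix over $U(\fg)$ that represents
\begin{gather*}
  P d^* d + P d P d^*
\end{gather*}
in an orthonormal basis of $\Lambda^n (\fg/\fk)^*$.
It is a sum of squares.
If $\tau \in \fg^*$ and $\omega \in \Lambda^n (\fg/\fk)^*$, then the contraction $\iota_\tau \omega$ lies in the range of $P$, and $|\tau \wedge \omega|^2 + |\iota_\tau \omega|^2 = |\tau|^2 |\omega|^2$.
This computes the principal symbol of $L_n$, and shows that $L_n$ is of Laplace type.

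\begin{fct}
  \label{fct:VanEst}
  For every unitary representation $V$ of $G$, the complex
  \begin{gather*}
    \Omega^\bullet(V) = \bigl( \Lambda^\bullet (\fg/\fk)^* \otimes V^\infty \bigr)^K,
  \end{gather*}
  with the differential $d$, has cohomology $H^\bullet(G,V)$.
\end{fct}
\begin{proof}
  By \cite{Bla}, the inclusion $V^\infty \subseteq V$ induces an isomorphism in continuous cohomology.
  The rest is van Est's theorem, see \cite[Chapter~IX, Section~5]{BW}.
\end{proof}

\begin{thm}
  \label{thm:BaderNowak}
  Let $G$ be a connected Lie group, and let $1 \leq n \leq \dim G/K$.
  Then $H^n(G,V) = 0$ for every unitary representation $V$ if and only if
  \begin{gather*}
    L_n + L_n^N - \varepsilon
  \end{gather*}
  is a sum of squares of matrices over $U(\fg)$, for some $N \geq 1$ and $\varepsilon > 0$.
\end{thm}
\begin{proof}
  Assume that the cohomology vanishes.
  Let $V$ be a unitary representation of $\widetilde{G}$, and let $v \in \Lambda^n (\fg/\fk)^* \otimes V^\infty$ satisfy $L_n v = 0$.
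  Then $dv = 0$ and $P d^* v = 0$.
  Since $\iota_Y v = 0$ for $Y \in \fk$, Cartan's formula shows that $v$ is annihilated by the diagonal action of $\fk$.
  The pre-image $\widetilde{K} \subseteq \widetilde{G}$ of $K$ is connected, because $G/K$ is simply connected, so $v$ is $\widetilde{K}$-invariant.
  The kernel $Z$ of $\widetilde{G} \rightarrow G$ is contained in $\widetilde{K}$ and acts trivially on $\fg$.
  Therefore the coordinates of $v$ belong to $V^Z$, which is a unitary representation of $G$, and $v$ is a cocycle in $\Omega^n(V^Z)$.
  By Fact~\ref{fct:VanEst} we have $v = du$ for some $u \in \Omega^{n-1}(V^Z)$, whence $\|v\|^2 = \langle P d^* v,u \rangle = 0$.
  By Lemma~\ref{lem:Gap}, there exists $\varepsilon > 0$ such that $L_n - 2\varepsilon$ is non-negative in every unitary representation of $\widetilde{G}$.
  It remains to apply Theorem~\ref{thm:Positivstellensatz} to this element, with $L = L_n$, $\eta = \varepsilon$ and $R = 1$.

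  Conversely, assume that we have a sum of squares, and let $V$ be a unitary representation of $G$.
  Every point $t$ of the spectrum of $\overline{L_n}$ satisfies $t \geq 0$ and $t + t^N \geq \varepsilon$.
  By Lemma~\ref{lem:Regularity}, $L_n$ is a bijection of $\Lambda^n (\fg/\fk)^* \otimes V^\infty$.
  The diagonal action of $K$ is unitary and commutes with $d$ and $P$, and hence with $d^*$ and $L_n$.
  Therefore $L_n$ is a bijection of $\Omega^n(V)$.
  Given a cocycle $z \in \Omega^n(V)$, we may thus write
  \begin{gather*}
    z = P d^* d u + d P d^* u, \qquad u \in \Omega^n(V).
  \end{gather*}
  Here $P d^* u \in \Omega^{n-1}(V)$.
  It follows that $w = P d^* d u$ is closed, so $\|w\|^2 = \langle du,dw \rangle = 0$.
  Thus $z$ is a coboundary, and we conclude by Fact~\ref{fct:VanEst}.
\end{proof}

For $n = 1$ this characterises property (T) for all connected Lie groups, simply connected or not.
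By Theorem~\ref{thm:Shalom}, in any degree, the identity exists as soon as the reduced cohomology of the irreducible representations vanishes.

\begin{qst}
  Is there a simply connected Lie group with property (T), and a basis of its Lie algebra, such that $\Delta^2 - \varepsilon \Delta$ is not a sum of squares for any $\varepsilon > 0$?
\end{qst}

\end{document}
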